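# Polylogarithmic Labels for Approximate Multi-Terminal Cuts and Flows

Claude

*Autonomous unpublished manuscript*

## Abstract

A Gomory–Hu tree stores the minimum cut between every two vertices, and it can be distributed into short vertex labels. We study the same task for cuts between *sets* of vertices. Chitnis, Kamma and Krauthgamer [WG 2016] asked whether such cuts admit fast queries and labeling schemes. They also asked whether similar storage allows a better approximation than the Gomory–Hu tree gives.

**Limits.** Exact answers need labels of $\Omega(n)$ bits, even for three query vertices. In directed graphs the same holds for every finite approximation factor.

**Our labeling schemes.** For undirected graphs with integer weights at most $W$, we give two deterministic schemes with relative error $\varepsilon$ on every query of at most $k$ vertices:

- labels of $2^{\mathrm{poly}(k/\varepsilon)}\log^2 n\log(nW)$ bits for group cut, multiway cut and multicut; and
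- labels of $O_{k,\varepsilon}(\log^2 n\log(nW))$ bits for concurrent multicommodity flow with arbitrary demands.

A query may also delete and insert edges. For fixed $k$ and $\varepsilon$, we therefore obtain near-linear space and polylogarithmic query time at any desired accuracy. We also obtain polylogarithmic fault-tolerant labels for approximate maximum flow.

## 1 Introduction

Gomory and Hu [13] showed that the minimum cuts between all pairs of vertices of an undirected graph fit into one tree. Katz, Katz, Korman and Peleg [17] gave a distributed version. Each vertex receives $O(\log n\log(nW))$ bits, and the minimum $s$–$t$ cut value is computed from the labels of $s$ and $t$ alone.

**More than two terminals.** In $(\alpha,\beta)$-Group Cut, we must separate a set of $\alpha$ vertices from a set of $\beta$ vertices. Chitnis, Kamma and Krauthgamer [6] proved that a graph can have $\Theta(n^{\alpha+\beta-1})$ distinct group cut values. They also gave tight bounds for Multiway Cut and Multicut, where the upper bounds go back to Hassin [16]. They asked for fast queries, for a labeling scheme, and for an improvement, with similar storage, on the factor $\alpha\beta$ that a Gomory–Hu tree provides.

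The standard representations of cuts give up either accuracy or query time. A cut sparsifier [3] has near-linear size and error $\varepsilon$, but each query must solve a cut problem on $n$ vertices. A tree sparsifier [20] supports fast queries, but Hajiaghayi [15] recently showed that its optimal worst-case quality is $\Theta(\log n)$.

**Edge failures.** An $s$–$t$ query after $f$ edge failures involves up to $2f+2$ vertices. For one failure in an unweighted graph, Baswana and Pandey [2] gave an exact all-pairs oracle with $O(n^2)$ space and constant query time. Bhanja, Parter and Petruschka [4] obtained $O(n)$ space with $O(n)$ query time. Choudhary, Kumar and Saggi [7] handle any number of updates exactly, even in digraphs. Their oracles use quadratic space and unit capacities, and require either a fixed pair or a bound on the flow value. Short fault-tolerant labels are known for connectivity [11, 19] and approximate distances [14]. To our knowledge, none were known for near-exact flow values in weighted graphs.

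We have two aims:

> 1. To answer all these cut and flow queries with error $\varepsilon$, reading only short labels of the vertices involved.
> 2. To identify a property of undirected cuts that can replace the Gomory–Hu tree when there are several terminals.

### 1.1 Our Model of Multi-Terminal Queries

Let $G$ be a simple undirected graph with $n$ vertices and integer weights in $[1,W]$. Fix $2\le r\le k$ and $\varepsilon\in(0,1)$.

> **$k$-Terminal Query**
>
> **Input:** The labels of a set $K$ of at most $k$ vertices, at most $k$ edges to delete, and at most $k$ edges to insert. Each listed edge has both ends in $K$ and comes with its weight, an integer in $[1,W]$. Let $G'$ be the updated multigraph.
>
> **Cut query:** Given a nonempty family $\mathcal C$ of maps $K\to[r]$, let $\mathrm{opt}$ be the least weight of bichromatic edges of $G'$ over all colorings $V\to[r]$ whose restriction to $K$ is in $\mathcal C$.
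>
> **Flow query:** Given positive demands on some pairs in $K$, let $\mathrm{opt}$ be the largest $t$ such that $t$ times the demands can be routed simultaneously in $G'$.
>
> **Output:** A number in $[(1-\varepsilon)\mathrm{opt},\mathrm{opt}]$.

**Modeling earlier problems.** Group Cut is a cut query with $r=2$ and one allowed coloring. Multiway Cut and Multicut are cut queries with $r=k$, where $\mathcal C$ consists of the colorings that separate the required pairs. A weight change is a deletion together with an insertion.

### 1.2 Our Results

**Theorem 1.** *Cut queries admit labels of $2^{\mathrm{poly}(k/\varepsilon)}\log^2n\log(nW)$ bits. For $r=2$, the labels can be constructed in time $O_{k,\varepsilon}(\mathrm{poly}(n,\log W))$.*

Our second result treats flows and places no restriction on the ratios between demands.

**Theorem 2.** *Flow queries admit labels of $O_{k,\varepsilon}(\log^2n\log(nW))$ bits, which can be constructed in time $O_{k,\varepsilon}(\mathrm{poly}(n,\log W))$.*

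All constructions and decoders are deterministic. A decoder runs in time $O_{k,\varepsilon}(1)$ times a fixed polynomial in the length of its input. Storing all labels improves the factor $\alpha\beta$ to $1+\varepsilon$ with a polylogarithmic overhead in space. This answers the approximation question of [6], and does so with fast queries and with labels.

Giving each edge its weight and the labels of its ends yields the following.

**Corollary 3.** *There are vertex and edge labels of $2^{\mathrm{poly}(f/\varepsilon)}\log^2n\log(nW)$ bits such that the labels of $s$, $t$ and any $f$ failed edges determine the remaining maximum $s$–$t$ flow up to relative error $\varepsilon$.*

**Landmarks for cuts.** Our main tool resembles hub labeling for distances [8]. At each weight scale, every vertex has logarithmically many *landmarks*. Any query can be split into two parts whose costs are almost additive once we fix the colors of a bounded number of common landmarks.

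To state the consequence, let $M$ be either $[r]$ with the discrete metric or $[0,1]^r$ with the $\ell_\infty$ metric. For $x:V\to M$ and a partial assignment $a:R\to M$, put
$$\mathrm{cost}(x)=\sum_{uv\in E}w(uv)\,\mathrm{dist}(x_u,x_v),\qquad F(a)=\min\{\mathrm{cost}(x):x|_R=a\}.$$

**Theorem 4.** *Let $T$ be a set of vertices of weighted degree at most $1$ in a graph with positive rational weights, and let $\eta\in(0,1]$. The vertices of $T$ have labels of $O_{k,r,\eta}(\log^2|T|)$ bits with the following property. For every $K\subseteq T$ with $|K|\le k$ and every $a:K\to M$, the labels of $K$ determine $F(a)$ up to additive error $\eta$. For $M=[r]$, the hidden constant is $2^{\mathrm{poly}(kr/\eta)}$.*

The label length here depends neither on the number of other vertices nor on how small the weights are.

## 2 Technical Overview

Most of the work is in Theorem 4. After a simple reduction, the terminals have bounded degree and pairwise connectivity at least $1$.

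**1. A first attempt.** We would like to split the graph along a light cut and guess the colors at the ends of its edges. This fails because a light cut may consist of very many tiny edges.

**2. Replacing edges by a few terminals.** We grow one side of the cut through $L$ nested sets. Their boundaries can all be routed to a bounded set $S$ of terminals with *total* congestion $3$. Two assignments that agree on $S$ must then nearly agree along one of these boundaries. We can exchange their parts there at relative cost $O(1/L)$.

**3. A hierarchy with few conflicts.** We choose a bounded set $H$ that meets every light set containing more than half of the terminals. Once $H$ is colored, a terminal interacts significantly only with a light region around it. We partition the terminals into light blocks so that each region meets few blocks. A query that spans several blocks is then split either by $H$, or by a block known to all its vertices. We recurse on the blocks.

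**4. Controlling the error.** The recursion changes the terminal set but never the graph. A query is split at most $k-1$ times, so the error does not depend on the depth of the hierarchy.

**5. Returning to general queries.** We truncate the weights at each power of two and attach pendant terminals. At the right scale, a deleted edge has bounded weight, so its contribution can be subtracted.

## 3 Preliminaries

For disjoint $X,Y\subseteq V$, let $w(X,Y)$ be the weight of the edges between them, and let $d(X)=w(X,V\setminus X)$. An edge *leaves* $X$ if it has exactly one end in $X$. We use submodularity and posimodularity:
$$d(X)+d(Y)\ge d(X\cap Y)+d(X\cup Y),\qquad d(X)+d(Y)\ge d(X\setminus Y)+d(Y\setminus X).$$

A *measure* is a nonnegative function on vertices, extended to sets by summation. A *grid of mesh $\xi$* is a finite subset of $M$ within distance $\xi$ of every point of $M$. For $M=[r]$ we take $M$ itself. Logarithms have base two and are taken to be at least $1$.

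For an integer $\Lambda\ge1$, a set $T$ is *$\Lambda$-linked* if $d(\{v\})\le\Lambda$ for all $v\in T$, and $d(P)\ge1$ for every $P$ that separates two vertices of $T$. Subsets of $\Lambda$-linked sets are $\Lambda$-linked.

**Observation 5.** *Restricting $a$ cannot increase $F(a)$. Changing $a$ at $v$, or removing $v$ from its domain, changes $F(a)$ by at most $d(\{v\})$. In particular, $F(a)$ is at most the total degree of its domain.*

Besides linear programming duality, we use two known results.

**Proposition 6** (Lovász and Cherkassky; see [21]). *For $S\subseteq V$ with $|S|\ge2$, there is a feasible fractional packing of paths between distinct vertices of $S$ in which, for every $t\in S$, the paths ending at $t$ have total value equal to the minimum cut between $t$ and $S\setminus\{t\}$. It can be found in polynomial time.*

**Proposition 7** ([1, 12]). *Suppose $d(P)\ge1$ for every $P$ separating two vertices of $T$. For any edge lengths $\ell\ge0$, one can find in polynomial time a tree in the graph that contains $T$ and has length at most $2\sum_e w(e)\ell(e)$.*

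## 4 Screening Sets

Throughout this section, $T$ is $\Lambda$-linked. Fix $\theta\in(0,1]$, and put $L=\lceil6/\theta\rceil$ and $\kappa=L^L$.

### 4.1 Screens and Additivity

For $x,y:V\to M$ and $Y\subseteq V$, let $[x,y]_Y$ be the assignment equal to $x$ on $Y$ and to $y$ elsewhere.

**Definition 8** (screen). Let $A,B\subseteq V$ be disjoint. A set $S$ *screens $A$ from $B$* if, for all $x,y:V\to M$ that agree on $S$, there is a set $Y$ with $A\subseteq Y\subseteq V\setminus B$ and
$$\mathrm{cost}([x,y]_Y)+\mathrm{cost}([y,x]_Y)\le(1+\theta)\bigl(\mathrm{cost}(x)+\mathrm{cost}(y)\bigr).$$

The property is preserved when $A$ or $B$ shrinks, or when $S$ grows.

**Lemma 9.** *Let $S$ screen $A$ from $B$, let $R\supseteq S$, and let $a:A\cup B\cup R\to M$. For $\Delta>0$, write $\bar F=\min\{F,\Delta\}$. Then $\bar F(a)$ differs by at most $2\theta\Delta$ from*
$$\min\{\Delta,\ \bar F(a|_{A\cup R})+\bar F(a|_{B\cup R})-\bar F(a|_R)\}.$$

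*Proof.* Let $F_A,F_B,F_R$ be the values of $F$ on the three restrictions. Both $F_A$ and $F_B$ lie between $F_R$ and $F(a)$. If either is at least $\Delta$, then both quantities in the statement equal $\Delta$. So assume $F_A,F_B<\Delta$.

Take $x$ and $y$ optimal for $a|_{A\cup R}$ and $a|_{B\cup R}$. The two assignments from Definition 8 extend $a$ and $a|_R$. Hence $F(a)+F_R\le(1+\theta)(F_A+F_B)$.

Next take $x$ and $y$ optimal for $a$ and $a|_R$. The two assignments now extend $a|_{A\cup R}$ and $a|_{B\cup R}$. Hence $F_A+F_B\le(1+\theta)(F(a)+F_R)$.

Together these give $|F(a)+F_R-F_A-F_B|\le\theta(F_A+F_B)\le2\theta\Delta$. ∎

The *boundary measure* of sets $Y_1,\dots,Y_L$ is
$$\mu(P)=\sum_{i=1}^L w(Y_i,P\setminus Y_i).$$
It places the weight of each edge leaving $Y_i$ on the outer end of that edge.

**Lemma 10.** *Suppose $A\subseteq Y_i\subseteq V\setminus B$ for all $i$, and $\mu(P)\le3d(P)$ for all $P\subseteq V\setminus S$. Then $S$ screens $A$ from $B$.*

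*Proof.* Let $x,y$ agree on $S$, and put $\varphi(v)=\mathrm{dist}(x_v,y_v)$. Exchanging $x$ and $y$ along $Y_i$ changes the combined cost only on edges leaving $Y_i$. By the triangle inequality, such an edge $e$ with outer end $v$ adds at most $2w(e)\varphi(v)$. Since $\varphi$ vanishes on $S$, the increases for all $L$ sets sum to at most
$$2\int_0^\infty\mu(\{\varphi>t\})\,dt\ \le\ 6\int_0^\infty d(\{\varphi>t\})\,dt\ =\ 6\sum_{uv\in E}w(uv)|\varphi(u)-\varphi(v)|.$$
This is at most $6(\mathrm{cost}(x)+\mathrm{cost}(y))$. As $6/L\le\theta$, some $Y_i$ satisfies Definition 8. ∎

### 4.2 Growing a Cut

The next lemma is the main step. Its congestion bound does not depend on $L$.

**Lemma 11.** *For disjoint $X,Q\subseteq V$, there are sets $X\subseteq Y_1\subseteq\dots\subseteq Y_L\subseteq V\setminus Q$ with $\sum_i d(Y_i)\le\kappa d(X)$ whose boundary measure satisfies*
$$\mu(P)\le2d(P)\qquad\text{for all }P\subseteq V\setminus Q.$$

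*Proof.* For $Z\subseteq V\setminus Q$, let $\mathrm{cl}(Z)$ minimize $d$ among the supersets of $Z$ that avoid $Q$. Put $Y_1=\mathrm{cl}(X)$. Every $Y_i$ will be of the form $\mathrm{cl}(Z)$, so no superset of it avoiding $Q$ has smaller boundary.

Given $Y_i$, let $E'$ be the set of edges with no end in $Y_i$. For $c:E'\to\mathbb R_{\ge0}$, let $d_c(P)$ be the $c$-weight of the edges of $E'$ leaving $P$. Consider the condition
$$w(Y_i,P)\le d_c(P)\qquad\text{for all }P\subseteq V\setminus(Y_i\cup Q).\tag{1}$$
It holds for $c=w$, because
$$d(Y_i\cup P)=d(Y_i)-w(Y_i,P)+d_w(P).\tag{2}$$

Starting from $c=w$, process the edges of $E'$ one at a time. Lower $c(e)$ as far as possible subject to (1) and $c(e)\ge w(e)/L$. Call $P$ *tight* if equality holds for it in (1). A tight set stays tight during this process. At the end, therefore, every edge with $c(e)>w(e)/L$ leaves a tight set.

The function $d_c(P)-w(Y_i,P)$ is submodular and nonnegative, so the union $P^*$ of all tight sets is tight. Thus $d_w(P^*)\le Ld_c(P^*)=Lw(Y_i,P^*)$, and (2) gives $d(Y_i\cup P^*)\le Ld(Y_i)$. Put $Y_{i+1}=\mathrm{cl}(Y_i\cup P^*)$. We perform this step for $i=1,\dots,L$. Then $d(Y_i)\le L^{i-1}d(X)$, which gives the first bound.

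Let $E_i$ be the set of edges with an end in $Y_{i+1}$ and no end in $Y_i$. These sets are pairwise disjoint. In step $i$ we have $c\le w$ on $E_i$ and $c=w/L$ on $E'\setminus E_i$.

Now fix $P\subseteq V\setminus Q$. An edge of $E'$ leaves $P\setminus Y_i$ exactly when it leaves $P$. Applying (1) to $P\setminus Y_i$ gives
$$w(Y_i,P\setminus Y_i)\ \le\ \frac{d(P)}L+\sum_{e\in E_i\text{ leaving }P}w(e).$$
Summing over $i$ yields $\mu(P)\le2d(P)$. ∎

### 4.3 Reducing the Number of Terminals

The following lemma is a weighted relative of Kleinberg's detection sets [18].

**Lemma 12.** *Let $\nu$ be a measure on $T$ of total mass $m$. There is a subset $S$ of its support with $|S|\le24m+1$ such that $\nu(P)\le d(P)$ for all $P\subseteq V\setminus S$.*

*Proof.* We repeatedly move mass, maintaining a set $S$ that carries all of it. Initially $S$ is the support of $\nu$. Suppose $s=|S|>24m+1$.

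By Proposition 6, there is a path packing in which each vertex of $S$ is an end of at least one unit of flow. Split $S$ into two sides. While some vertex has less than $1/3$ unit of flow to the other side, move it across. Each move raises the crossing flow by more than $1/3$, so this terminates.

At least $s/2$ vertices have mass at most $2m/s$, and at least $s/4$ of them lie on one side. Send the mass of these latter vertices to the other side along their crossing paths, in proportion to the path values. Then remove them from $S$.

A path carries at most $6m/s$ times its value. Hence the mass of any set $P$ changes by at most $(6m/s)d(P)$ in this round. Each round multiplies $|S|$ by at most $3/4$, and the last round starts with $s>24m$. The total change is therefore at most $\frac14\sum_{j\ge0}(3/4)^j d(P)=d(P)$. A set avoiding the final $S$ ends with mass zero, which proves the claim. ∎

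**Lemma 13.** *Let $X\subseteq V$.*

1. *For every $H$ disjoint from $X$, there is a set $X'$ with $X\subseteq X'\subseteq V\setminus H$ and $d(X')\le\kappa d(X)$ such that $H$ screens $X$ from $V\setminus X'$.*
2. *If $T\not\subseteq X$, there is a set $S_X\subseteq T$ of size at most $24\kappa d(X)+1$ that screens $X$ from $T\setminus X$.*

*Proof.* For the first part, apply Lemma 11 with $Q=H$, put $X'=Y_L$, and use Lemma 10.

For the second part, apply Lemma 11 with $Q=T\setminus X$. By the max-flow min-cut theorem, $\mu$ can be sent to $Q$ using capacities $2w$. Let $\nu$ be the resulting measure on $Q$. Its mass is at most $\kappa d(X)$, and $\mu(P)\le\nu(P)+2d(P)$ for every $P\subseteq V$. Let $S_X$ be given by Lemma 12 for $\nu$. Then $\mu(P)\le3d(P)$ whenever $P$ avoids $S_X$, and Lemma 10 applies. ∎

## 5 Additive Approximation for Terminals of Bounded Degree

We now prove Theorem 4. We first assume that $T$ is $\Lambda$-linked, and remove this assumption at the end. Set
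$$\Delta=k\Lambda,\qquad\theta=\frac{\eta}{5k\Delta},\qquad D=\kappa^k\Lambda,\qquad q=48\kappa D+1,\qquad\bar F=\min\{F,\Delta\},$$
with $\kappa$ as in Section 4.

### 5.1 Step 1: Partitioning into Blocks

**Lemma 14.** *Let $\emptyset\ne H\subseteq U\subseteq T$, and let $\mathcal Z$ be a family of subsets of $V\setminus H$, each of boundary at most $D$. There are disjoint sets, called blocks, that avoid $H$ and cover $U\setminus H$, such that:*

1. *every block meets $U$ and has boundary at most $D$; and*
2. *for each $Z\in\mathcal Z$, the set $Z\cap U$ meets at most $10D$ blocks.*

*Proof.* Start with the singletons of $U\setminus H$, which satisfy everything except possibly the second property. Every block separates a vertex of $U$ from $H$, so its boundary is at least $1$. We use the potential $\Phi=\sum_C(d(C)-1/2)$, in which every term is at least $1/2$. Apply the following rules for $Z\in\mathcal Z$ as long as possible.

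*Split.* Suppose both $C_1=C\cap Z$ and $C_2=C\setminus Z$ meet $U$, and $w(C_1,C_2)\le1/8$. Replace the block $C$ by $C_1$ and $C_2$. We have $d(C_1)+d(C_2)\le d(C)+1/4$, and both terms are at least $1$. Hence both are at most $D$, and $\Phi$ drops by at least $1/4$.

*Merge.* Suppose at least $2D$ blocks $C$ satisfy $C\cap U\subseteq Z$. Delete them and add a set $Z'=Z$. This lowers $\Phi$ by at least $1/2$. To restore disjointness, consider each remaining block $C$ in turn. By posimodularity, we can replace $C$ by $C\setminus Z'$, or $Z'$ by $Z'\setminus C$, without increasing the boundary of the replaced set. The union is unchanged. Finally, discard the sets that no longer meet $U$. Their terms were positive before the uncrossing, so $\Phi$ has still dropped by at least $1/2$.

The process stops after at most $4\Lambda|U|$ steps. Fix $Z\in\mathcal Z$. Fewer than $2D$ blocks have $C\cap U\subseteq Z$. Every other block meeting $Z\cap U$ contains edges leaving $Z$ of total weight more than $1/8$. There are at most $8D$ such blocks. ∎

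### 5.2 Step 2: Describing Light Sets

The decoder will have to test whether a terminal belongs to a light set. We use orders with few crossings, an idea from range searching [5].

**Lemma 15.** *Let $\mathcal Y$ be a nonempty family of sets of boundary at most $D$. There are $O(\log|\mathcal Y|)$ linear orders of $T$ such that, for each $Y\in\mathcal Y$, membership in $Y$ changes at most $8D$ times along one of them.*

*Proof.* Let $\ell(e)$ count the sets of $\mathcal Y$ that $e$ leaves. Proposition 7 gives a tree containing $T$ of length at most $2D|\mathcal Y|$. At least half of the sets are left by at most $4D$ tree edges. Order $T$ by first visit in a depth-first traversal. Each tree edge is traversed twice, so this order serves those sets. Repeat with the remaining sets. ∎

A set $Y$ is *described* by the index of its order, the membership of the first terminal, and the positions of the changes. Membership of $u\in T$ can be read from this description and the positions of $u$ in the orders.

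### 5.3 Step 3: Choosing the Landmarks

**Lemma 16** (Landmark Lemma). *Each $v\in T$ can be given a set $N(v)\subseteq T$ containing $v$, of size $O(qD\log|T|)$, and a record of $O(kqD\log^2|T|)$ bits, such that the following holds. From the records of any $K\subseteq T$ with $2\le|K|\le k$, one can compute a partition of $K$ into nonempty sets $A,B$ and a set*
$$S\subseteq\bigcap_{v\in K}N(v),\qquad|S|\le q,$$
*that screens $A$ from $B$.*

*Proof.* **Construction.** We recursively partition sets $U\subseteq T$, starting from $T$ and stopping at singletons. All boundaries are taken in the original graph.

Apply Lemma 12 to the measure that gives each vertex of $U$ mass $2D/|U|$. This yields a nonempty $H\subseteq U$ with $|H|\le48D+1\le q$ such that
$$|P\cap U|\le|U|/2\quad\text{whenever }P\subseteq V\setminus H\text{ and }d(P)\le D.\tag{3}$$

For each $v\in U\setminus H$, apply the first part of Lemma 13 $k$ times. We obtain sets
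$$\{v\}=X_0(v)\subseteq X_1(v)\subseteq\dots\subseteq X_k(v)\subseteq V\setminus H$$
with $d(X_i(v))\le\kappa^i\Lambda\le D$, where $H$ screens $X_i(v)$ from $V\setminus X_{i+1}(v)$.

Apply Lemma 14 to the family of sets $X_k(v)$. For each block $C$, the second part of Lemma 13 gives a set $S_C$ of size at most $q$. The *parts* of $U$ are the sets $C\cap U$ and the singletons of $H$. By (3), each has size at most $|U|/2$. We recurse on the parts, so the depth is at most $\log|T|$. Finally, apply Lemma 15 to the $O(k|T|\log|T|)$ sets $X_i(v)$ from all levels.

**Records.** Number the vertices of $T$. Name each part, and its block if it has one, by the least vertex of the part. The record of $v$ contains its number and its positions in the orders. For each non-singleton $U\ni v$ in the recursion, it also contains:

- the set $H$ and the name of the part containing $v$;
- if $v\notin H$, the descriptions of $X_0(v),\dots,X_k(v)$;
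- if $v\notin H$, the name of every block $C$ meeting $X_k(v)\cap U$, together with $S_C$.

Let $N(v)$ consist of $v$ and all the sets $H$ and $S_C$ in its record. At most $10D$ blocks are listed per level, which gives both size bounds.

**Splitting a query.** Let $U$ be the deepest set of the recursion containing $K$. It is found by comparing the names of parts. There are three cases, and the records tell us which one holds.

*Case 1: some $v\in K$ lies in $H$.* Take $A=\{v\}$ and $S=H$. Definition 8 holds with $Y=\{v\}$, since the exchange merely swaps $x$ and $y$.

*Case 2: $K\cap H=\emptyset$, and $K\not\subseteq X_k(v)$ for some $v\in K$.* The $k+1$ sets $K\cap X_i(v)$ are nested, nonempty, proper subsets of $K$. Hence $K\cap X_i(v)=K\cap X_{i+1}(v)$ for some $i$. Take this set as $A$, and take $S=H$.

*Case 3: $K\cap H=\emptyset$, and $K\subseteq X_k(v)$ for every $v\in K$.* Let $C$ be any block meeting $K$. By the choice of $U$, it does not contain $K$. It meets $X_k(v)\cap U$ for every $v\in K$, so all these vertices have recorded $S_C$. Take $A=K\cap C$ and $S=S_C$.

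In every case, $S$ screens $A$ from $B=K\setminus A$. ∎

### 5.4 Step 4: The Decoder

Suppose for now that the label of $v$ contains its record and a *local estimator* $\mathrm{Loc}_v$. Given $R\subseteq N(v)$ with $|R|\le kq$ and $b:R\to M$, it returns $\bar F(b)$ up to error $\theta$. Fix a grid $M_0$ of mesh $\theta/(q\Lambda)$.

> **Algorithm** $\mathrm{Est}(K,R,a)$
>
> **Invariant:** $R\subseteq\bigcap_{v\in K}N(v)$, $\ |R|\le(k-|K|)q$, and $a:K\cup R\to M$.
>
> 1. Pick $v\in K$. If $K=\{v\}$, return $\mathrm{Loc}_v(a)$.
> 2. Compute $A,B,S$ by Lemma 16, and put $R'=R\cup S$.
> 3. For every extension $a'$ of $a$ to $K\cup R'$ whose new values lie in $M_0$, compute
> $$\min\{\Delta,\ \mathrm{Est}(A,R',a'|_{A\cup R'})+\mathrm{Est}(B,R',a'|_{B\cup R'})-\mathrm{Loc}_v(a'|_{R'})\}.$$
> 4. Return the least of these values.

**Lemma 17.** *For $1\le|K|\le k$, we have $|\mathrm{Est}(K,\emptyset,a)-F(a)|\le\eta$.*

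*Proof.* The invariant is maintained because $|S|\le q$ and $|A|,|B|<|K|$. It also ensures that every call to a local estimator is valid.

We show by induction that $\mathrm{Est}(K,R,a)$ is within $(5|K|-4)\theta\Delta$ of $\bar F(a)$. This holds for singletons, as $\Delta\ge1$. In general, the two recursive calls have total error at most $(5|K|-8)\theta\Delta$. The local estimator adds $\theta$, and Lemma 9 adds $2\theta\Delta$. So the value computed for $a'$ is within $(5|K|-5)\theta\Delta$ of $\bar F(a')$.

Every extension has $\bar F(a')\ge\bar F(a)$. Rounding an optimal assignment for $a$ at the at most $q$ new vertices gives one with $\bar F(a')\le\bar F(a)+\theta$. This completes the induction.

In the initial call, $F(a)\le k\Lambda=\Delta$, so $\bar F(a)=F(a)$. The error is at most $5k\theta\Delta=\eta$. ∎

### 5.5 Step 5: Small Witnesses

The number $kq$ is exponential in our parameters. For colorings, polynomially many vertices already witness the value of $\bar F$. The proof uses the isolating-cut exchange of Dahlhaus et al. [10].

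**Lemma 18.** *There is a number $k'$ such that every $b:R\to M$ with $R\subseteq T$ and $|R|\le kq$ has a restriction $b'$ to at most $k'$ vertices with $\bar F(b')\ge\bar F(b)-\theta/2$. For the cube, $k'=kq$. For $M=[r]$, we can take $k'=O(r^2\Delta^2/\theta)$.*

*Proof.* Only $M=[r]$ needs an argument. While $F(b)>2\Delta$, remove a vertex from $R$. Each removal lowers $F$ by at most $\Lambda\le\Delta$, so $\bar F$ does not change. We may thus assume $F(b)\le2\Delta$. We may also assume that $b$ uses at least two colors, as otherwise $F(b)=0$. Put $\gamma=\theta/(4r\Delta)$.

For each used color $c$, let $R_c=b^{-1}(c)$. Let $I_c\supseteq R_c$ be a minimum cut separating $R_c$ from $R\setminus R_c$. Take a maximum flow between these sets, and let $\nu_c$ be its source measure on $R_c$. Its mass is $d(I_c)\le2\Delta$, and $\nu_c(P)\le d(P)$ for all $P\subseteq I_c$.

Lemma 12, applied to $\nu_c/\gamma$, gives $S_c\subseteq R_c$ of size at most $48\Delta/\gamma+1$ with $\nu_c(P)\le\gamma d(P)$ whenever $P$ avoids $S_c$. Let $b'$ be the restriction of $b$ to $\bigcup_cS_c$.

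Start with an optimal coloring $x$ for $b'$. For each used color $c$ in turn, recolor all of $I_c$ with $c$. This corrects $R_c$ and changes no other vertex of $R$. Let $X$ be the class of $c$ just before this step, so that $X\supseteq S_c$. The cost rises by at most
$$d(X\cup I_c)-d(X)\ \le\ d(I_c)-d(X\cap I_c)\ \le\ \nu_c(V\setminus X)\ \le\ \gamma d(X),$$
which is at most $\gamma$ times the current cost. Hence $F(b)\le(1+\gamma)^rF(b')$. It follows that $F(b')\ge(1-r\gamma)F(b)\ge F(b)-\theta/2$. ∎

### 5.6 Assembling the Labels

**Lemma 19.** *For a $\Lambda$-linked set $T$, there are labels of $O_{k,r,\Lambda,\eta}(\log^2|T|)$ bits that determine $F$ on any $k$ terminals up to error $\eta$. For $M=[r]$, the hidden constant is $2^{\mathrm{poly}(kr\Lambda/\eta)}$.*

*Proof.* It remains to implement $\mathrm{Loc}_v$. It suffices to estimate $F$ within $\theta/2$ on subsets of $N(v)$ of size at most $k'$. By Lemma 18 and monotonicity, the largest estimate over the restrictions of $b$ to such subsets, capped at $\Delta$, is then within $\theta$ of $\bar F(b)$.

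Below, $p$ denotes a quantity that depends only on $k,r,\Lambda,\eta$ and may grow from line to line. For $M=[r]$, it is polynomial in $kr\Lambda/\eta$. By Lemma 16, $|N(v)|\le2^p\log|T|$, and a record has at most $2^p\log^2|T|$ bits.

*First scheme.* Let $v$ store a table. It has an entry for every assignment of at most $k'$ vertices of $N(v)$ into a grid of mesh $\theta/(4k'\Lambda)$. The entry is the value of $F$, rounded to a multiple of $\theta/4$. By Observation 5, this gives accuracy $\theta/2$. With Lemma 17, we obtain a correct labeling scheme with labels of $(2\log|T|)^p$ bits.

*Second scheme.* The set $N(v)$ is itself $\Lambda$-linked. Apply the first scheme to it, with query size $k'$ and error $\theta/2$. Let $v$ store all the resulting labels in place of its table. Since $y^p\le(2p)^p2^y$ for $y\ge0$, they occupy at most
$$|N(v)|\,(2\log|N(v)|)^p\ \le\ 2^{O(p\log p)}|N(v)|^2\ \le\ 2^{O(p\log p)}\log^2|T|$$
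bits. ∎

*Proof of Theorem 4.* Put $\Lambda=\lceil3k/\eta\rceil$ and $\delta=1/\Lambda$. Call two vertices of $T$ equivalent if every cut separating them has weight at least $\delta$. After multiplying all weights by $\Lambda$, each equivalence class is $\Lambda$-linked. Label each class by Lemma 19 with error $1$, which is error $\delta$ in the original units. Add the name of the class to each label. The decoder sums the estimates for the classes meeting $K$.

If $K$ meets several classes, some set $X$ with $d(X)<\delta$ splits $K$, and it splits no class. Let $a_1$ and $a_2$ be the restrictions of $a$ to the two sides. Combining optimal assignments along $X$ gives $F(a)\le F(a_1)+F(a_2)+\delta$. Conversely, take an optimal assignment for $a$ and make it constant on one side or on the other. This gives $F(a_1)+F(a_2)\le F(a)+2\delta$.

After at most $k-1$ such splits, each piece lies in one class. The total error is at most $2(k-1)\delta+k\delta\le\eta$. ∎

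**Running time.** Each decrease in Lemma 11 takes two minimum cut computations, one for each end of the edge being in $P$. The local search in Lemma 12 makes $O(\Lambda|T|)$ moves per round, and that in Lemma 14 makes $O(\Lambda|T|)$ moves. A table entry is a minimum cut for $M=[2]$ and a linear program for the cube. In these two cases the construction takes polynomial time, up to a factor depending on $k,r,\eta$. For $M=[r]$ with $r\ge3$, we compute the entries by exhaustive search. The decoder makes $O_{k,r,\eta}(1)$ passes over the labels.

## 6 $(1-\varepsilon)$-Approximation for Cut Queries

Let $W^*=(n^2+k)W$, which bounds the total weight of $G'$. A *scale* is a power of two $\lambda$ with $1\le\lambda\le2k^2W^*$. There are $O(\log(knW))$ scales. Let $G_\lambda$ and $G'_\lambda$ be obtained by replacing every weight $w(e)$ by $w_\lambda(e)=\min\{w(e),\lambda\}$.

**Lemma 20.** *For every scale $\lambda$ and $\eta\in(0,1]$, there are labels of $O_{k,r,\eta}(\log^2n)$ bits with the following property. Given a query and a function $h:M^K\to\mathbb R$ that is $\lambda$-Lipschitz in each argument, they determine*
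$$\min_{x:V\to M}\bigl(\mathrm{cost}_{G'_\lambda}(x)+h(x|_K)\bigr)\tag{4}$$
*up to error $2\eta\lambda$. For $M=[r]$, the hidden constant is $2^{\mathrm{poly}(kr/\eta)}$.*

*Proof.* Attach to each vertex of $G_\lambda$ a new pendant vertex by an edge of weight $3k\lambda$. Divide all weights by $3k\lambda$, and apply Theorem 4 to the pendant vertices with error $\eta/(3k)$. Each vertex takes the label of its pendant. In the original units, we can then estimate
$$\hat F(a)=\min_x\Bigl(\mathrm{cost}_{G_\lambda}(x)+3k\lambda\sum_{v\in K}\mathrm{dist}(a_v,x_v)\Bigr)$$
within $\eta\lambda$. The decoder also knows the function
$$h'(a)=h(a)+\sum_{uv\text{ inserted}}w_\lambda(uv)\,\mathrm{dist}(a_u,a_v)-\sum_{uv\text{ deleted}}w_\lambda(uv)\,\mathrm{dist}(a_u,a_v).$$

The value (4) equals $\min_x(\mathrm{cost}_{G_\lambda}(x)+h'(x|_K))$. The function $h'$ is $3k\lambda$-Lipschitz in each argument. Hence, for fixed $x$, the quantity $h'(a)+3k\lambda\sum_v\mathrm{dist}(a_v,x_v)$ is minimized by $a=x|_K$. So (4) equals $\min_a(\hat F(a)+h'(a))$.

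The function $\hat F+h'$ is $6k\lambda$-Lipschitz in each argument. Restricting $a$ to a grid of mesh $\eta/(6k^2)$ therefore loses at most another $\eta\lambda$. ∎

*Proof of Theorem 1.* Use Lemma 20 at every scale, with $M=[r]$ and $\eta=\varepsilon/8$. Let $h$ be $0$ on $\mathcal C$ and $\lambda$ elsewhere.

Truncation preserves every coloring cost below $\lambda$ and keeps all other costs at least $\lambda$. A constant coloring shows that (4) is at most $\lambda$. Hence (4) equals $\min\{\mathrm{opt},\lambda\}$. Let $z_\lambda$ be its estimate, and return
$$\max\Bigl\{0,\ \max_\lambda(z_\lambda-2\eta\lambda)\Bigr\}.$$

This is at most $\mathrm{opt}$. If $\mathrm{opt}>0$, then $1\le\mathrm{opt}\le W^*$, and some scale lies in $[\mathrm{opt},2\,\mathrm{opt})$. That scale contributes at least $\mathrm{opt}-4\eta\lambda\ge(1-\varepsilon)\mathrm{opt}$. ∎

## 7 $(1-\varepsilon)$-Approximation for Flow Queries

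Let $\sigma=(\sigma_i)$ be positive demands on at most $k^2$ pairs $(s_i,t_i)$ of distinct vertices of $K$. Write $\mathrm{opt}(\sigma)$ for the concurrent flow value in $G'$. The *deficiency* $\mathrm{def}(\sigma)$ is $\sum_i\sigma_i$ minus the largest total flow that can be routed when commodity $i$ sends at most $\sigma_i$.

**Lemma 21.** *If $\sum_i\sigma_i\le\lambda$, the labels of Lemma 20 for $M=[0,1]^k$ determine $\mathrm{def}(\sigma)$ within $2\eta\lambda$.*

*Proof.* Flow on simple paths puts at most $\lambda$ on any edge, so we may work in $G'_\lambda$. Linear programming duality gives
$$-\mathrm{def}(\sigma)=\min_{\ell\ge0}\Bigl(\sum_e w_\lambda(e)\ell(e)-\sum_i\sigma_i\min\{1,\mathrm{dist}_\ell(s_i,t_i)\}\Bigr).$$

Put $h(a)=-\sum_i\sigma_i\|a_{s_i}-a_{t_i}\|_\infty$, which is $\lambda$-Lipschitz in each argument. We claim that the minimum above equals (4). Given $x$, take $\ell(uv)=\|x_u-x_v\|_\infty$. Given $\ell$, take $x_u=(\min\{1,\mathrm{dist}_\ell(u,v)\})_{v\in K}$, padded with zeros. Neither transformation increases the objective. ∎

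An additive error can hide a very small demand. We therefore show that demands of very different sizes can be treated separately. Put $\gamma=\varepsilon/3$ and $\Gamma=2k^3/\gamma$. Sort the demands, and divide them into *groups* wherever two consecutive values have ratio greater than $\Gamma$.

**Lemma 22.** *If each group can be routed on its own, then $\sigma/(1+\gamma)$ can be routed.*

*Proof.* Let $\ell$ be positive edge lengths with $\sum_ew(e)\ell(e)=1$, and put $\rho_i=\mathrm{dist}_\ell(s_i,t_i)$. By duality and continuity, it suffices to prove $\sum_i\sigma_i\rho_i\le1+\gamma$. Each commodity is routable, so $\rho_i\le1/\sigma_i$.

View each edge as a segment of length $\ell(e)$. For a group $g$, put
$$r_g=\frac1{\Gamma\max_{i\in g}\sigma_i},\qquad R_g=\frac1{\min_{i\in g}\sigma_i}.$$
The *zone* of $g$ consists of the points whose distance from $K$ lies in $(r_g,R_g]$. The zones are disjoint, by the definition of the groups. Let $\ell_g(e)$ be the length of the part of $e$ in the zone of $g$. Then $\sum_g\ell_g\le\ell$.

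We claim that for $i\in g$, every $s_i$–$t_i$ path has $\ell_g$-length at least $\rho_i-2kr_g$. If the path gets farther than $R_g$ from $K$, it crosses the zone. Its $\ell_g$-length is then at least $R_g-r_g\ge\rho_i-r_g$.

Otherwise, its points outside the zone lie in the closed balls of radius $r_g$ around the vertices of $K$. Follow the path. On reaching a ball, go through its center to the last point of the path in that ball. Each ball is used at most once, at cost at most $2r_g$, and the rest of the resulting walk lies in the zone. This proves the claim.

Since group $g$ is routable, $\sum_{i\in g}\sigma_i(\rho_i-2kr_g)\le\sum_ew(e)\ell_g(e)$. Summing over the groups and using $\sigma_ir_g\le1/\Gamma$ gives $\sum_i\sigma_i\rho_i\le1+2k^3/\Gamma=1+\gamma$. ∎

*Proof of Theorem 2.* Use Lemma 20 at every scale, with $M=[0,1]^k$ and $\eta=\gamma\Gamma^{-k^2}/(8k^2)$.

First suppose that $\sigma$ is a single group, and rescale it so that its largest demand is $1$. All its demands are at least $\Gamma^{-k^2}$. If every pair is connected in $G'$, then $1/k^2\le\mathrm{opt}(\sigma)\le W^*$. Otherwise $\mathrm{opt}(\sigma)=0$.

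Test every $t=(1+\gamma)^j/k^2\le W^*$, where $j\ge0$ is an integer. Let $\lambda$ be the least power of two that is at least $k^2t$. Estimate $\mathrm{def}(t\sigma)$ by Lemma 21, and accept $t$ if the estimate is at most $2\eta\lambda$.

Every tested $t\le\mathrm{opt}(\sigma)$ is accepted. If $t$ is accepted, then
$$\mathrm{def}(t\sigma)\le4\eta\lambda\le8\eta k^2t=\gamma t\,\Gamma^{-k^2}.$$
In that case some feasible flow serves at least a $1-\gamma$ fraction of every demand in $t\sigma$. Let $z$ be the largest accepted value, or zero if there is none. We have shown that
$$(1-\gamma)z\le\mathrm{opt}(\sigma)\le(1+\gamma)z.$$

For general $\sigma$, compute such an estimate $z_g$ for each group $\sigma^g$, undoing the rescaling. Groups are unaffected by multiplying all demands by one number, so Lemma 22 gives
$$\frac{\min_g\mathrm{opt}(\sigma^g)}{1+\gamma}\le\mathrm{opt}(\sigma)\le\min_g\mathrm{opt}(\sigma^g).$$
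Return $\frac{1-\gamma}{1+\gamma}\min_gz_g$. This is at most $\mathrm{opt}(\sigma)$, and at least $\frac{1-\gamma}{(1+\gamma)^2}\mathrm{opt}(\sigma)\ge(1-\varepsilon)\mathrm{opt}(\sigma)$. ∎

## 8 Lower Bounds

The following standard arguments explain the restrictions in our theorems. A storage lower bound for exact group cuts already appears in [6].

**Proposition 23.**

1. *Exact group cut queries on at most three vertices need labels of $\Omega(n)$ bits, even for $W\le n$. With relative error $\varepsilon$, they need $\Omega(\min\{n,1/\varepsilon\})$ bits.*
2. *In directed graphs, approximating $s$–$t$ cuts within any finite factor needs labels of $\Omega(n)$ bits.*
3. *Unless $\mathsf P=\mathsf{NP}$, the construction time in Theorem 1 cannot be extended to $r=3$.*

*Proof.* For the first part, take any unweighted graph $J$ on $n-1$ vertices. Join a new vertex $z$ to all of them by edges of weight $n$. The minimum cut between $u$ and $z$ has value $n+\deg_J(u)$. The minimum cut between $\{u,v\}$ and $z$ has value
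$$2n+\deg_J(u)+\deg_J(v)-2\cdot\mathbf 1[uv\in E(J)].$$
So the $n$ labels determine $J$, and for some $J$ one of them has $\Omega(n)$ bits. These values are integers below $4n$, so error $\varepsilon\le1/(4n)$ still determines them. For larger $\varepsilon$, use this construction on $\Theta(1/\varepsilon)$ vertices and add isolated vertices.

For the second part, direct all edges of a bipartite graph from left to right. The minimum cut from a left vertex to a right vertex is positive exactly when they are adjacent. The labels again determine the graph.

For the third part, such a construction and its decoder would approximate the value of three-terminal Multiway Cut to any fixed accuracy in polynomial time. That problem is APX-hard [10]. ∎

## 9 Conclusion

We showed that cuts and flows among any fixed number of vertices can be approximated arbitrarily well from polylogarithmic labels, also after edge updates. The reason is that a light edge cut behaves like a separator made of a bounded number of terminals, however many edges it contains.

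**Future directions.**

- **Dependence on the parameters.** Can the label length be made polynomial in $1/\varepsilon$ for fixed $k$? For flows, our constant is an iterated exponential.
- **Faster preprocessing.** Can the labels for group cuts be constructed in almost linear time?
- **Vertex failures.** Deleting a vertex can remove unboundedly many edges, so the subtraction in Lemma 20 does not apply. Do labels of this accuracy exist under vertex failures, as connectivity labels do [19]?
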